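\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Tb}{\bar\Theta}
\newcommand{\eb}{\bar e}
\newcommand{\pb}{\bar p}
\newcommand{\Pb}{\bar P}
\newcommand{\Rb}{\bar R}
\newcommand{\Xb}{\bar X}
\newcommand{\Zb}{\bar Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Linear instability of naked singularities]{The linear instability of Christodoulou's naked singularities outside spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linearized Einstein-scalar field equations on the $k$-self-similar naked singularities of Christodoulou, without symmetry assumptions. For every $0<k^2<1/3$ we construct infinitely many growing modes which are not pure gauge and whose free data are one derivative more regular than the background. There is such a mode for every large angular number $\ell$, and for every $\ell\geq2$ if $k$ is small. The growth rates tend to $1-k^2$ as $\ell\to\infty$.
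\end{abstract}
\maketitle

\section{Introduction}

The weak cosmic censorship conjecture predicts that naked singularities do not form in generic gravitational collapse. Its best understood model is the Einstein-scalar field system
\begin{equation}\label{ESF}
Ric(g)=2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0.
\end{equation}
For each $k>0$ with $k^2<1/3$, Christodoulou \cite{C94} constructed a spherically symmetric, self-similar solution of \eqref{ESF} with a naked singularity. It is smooth inside the past light cone $\cN$ of the singularity. At $\cN$ the scalar field is only of class
\[
C^{1,\alpha},\qquad \alpha=\frac{k^2}{1-k^2},
\]
which is called the threshold regularity. To decide whether these examples are exceptional, one has to understand their perturbations.

Below the threshold they are unstable because of the blue-shift along $\cN$. Christodoulou \cite{C99} proved this for spherical perturbations of bounded variation. Li and Liu \cite{LiLiu} and An \cite{An} treated non-spherical perturbations supported outside $\cN$. Li \cite{Li} and Li and Li \cite{LiLi} produced trapped surfaces from interior perturbations, spherical and non-spherical respectively, which are small in every regularity below the threshold.

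At and above the threshold, the results in the literature point toward stability. Singh \cite{S1,S2} showed that regularity suppresses the blue-shift in the exterior. For small $k$ he also proved that sufficiently regular solutions of the scalar wave equation obey self-similar bounds in the interior, and that their non-spherical part decays. In the recent preprints \cite{SZ,Z}, Singh and Zheng and then Zheng state linear and nonlinear stability theorems at the threshold, for small $k$ and within spherical symmetry. Whether stability holds at and above the threshold without symmetry is posed as an open question in \cite[Section 1.2]{LiLi}. For two other self-similar solutions of \eqref{ESF} no growing non-spherical mode was found; see Frolov \cite{F} for the Roberts solution and the numerical work of Mart\'in-Garc\'ia and Gundlach \cite{MG} for the Choptuik solution.

We answer this question in the negative for the linearized equations, in the whole range $0<k^2<1/3$. The instability is different from the blue-shift, and it does not appear for a test field. In a null coordinate $v$ which is regular at $\cN=\{v=0\}$, the homothety is $r\partial_r+(1-k^2)v\partial_v$. Relative to the shrinking scale of the solution, a displacement of $v$ by a function of the angles therefore grows with exponent $1-k^2$. On a smooth background this would be a change of coordinates. Here $\cN$ carries a weak singularity of $\phi$, and displacing it changes the shape of a converging wave front. We show that the displacement can be corrected to an exact solution which is regular in coordinates that follow the front. The picture resembles the instability of converging shocks \cite[Chapter 8]{W}.

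The proof uses two descriptions of a perturbation. Away from $\cN$ we use the gauge-invariant quantities of Regge and Wheeler \cite{RW}, in the covariant form of Gerlach and Sengupta \cite{GS}. These lose regularity at $\cN$. There we add a gauge variable, which solves a transport equation whose source is one of the invariants. The two descriptions are matched by an Evans function (see \cite{AGJ}). In the limits $\ell\to\infty$ and $k\to0$ the displacement becomes a regular pure gauge solution and gives a simple zero of this function. The zero persists near these limits. Since the background is not smooth, the corresponding solution is then no longer pure gauge.

\begin{theorem}[rough version]
Let $0<k^2<1/3$. For every sufficiently large $\ell$, the linearization of \eqref{ESF} at the $k$-self-similar solution has a growing mode with angular number $\ell$ which is not pure gauge. The mode is smooth inside $\cN$ and its free data are $C^{2,\alpha}$ up to $\cN$. The growth rate tends to $1-k^2$ as $\ell\to\infty$. If $k$ is small, there is such a mode for every $\ell\geq 2$.
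\end{theorem}

Thus linear stability fails above the threshold, even up to finite codimension. The limiting rate $1-k^2$ is more than twice the blue-shift exponent $k^2$. The theorem is linear, and we make no claim about the nonlinear end state of the instability.

Section 2 describes the background and the equations and ends with the precise theorem. Sections 3 and 4 treat the solutions near the axis and near $\cN$. We match them in section 5. The computations are collected in two appendices.

\section{Preliminary}

\subsection{$k$-self-similar spacetime}
Put $q=1-k^2$ and let $\gamma$ be the metric of the unit sphere. The interior of $\cN$ is the region $\cI=\{u>0,\ r\geq 0\}$ with
\[
g=-FA^2du^2-2A\,du\,dr+r^2\gamma .
\]
Here $A$, $F$ and $\phi+k\log u$ are functions of $r/u$, and $A=F=1$ on the axis $r=0$. The level sets of $u$ are ingoing null cones. On the axis, $u$ is the proper time that remains until the singularity. The field $S=u\partial_u+r\partial_r$ satisfies $\mathcal L_Sg=2g$ and $S\phi=-k$. From \cite{C94} we need only that this solution exists and is smooth on $\cI$, including the axis (see also \cite[Section 1.1]{SZ}).

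We use the null frame $e=\partial_r$, $\eb=\frac F2\partial_r-A^{-1}\partial_u$, for which $g(e,\eb)=1$, and we write
\[
\Theta=re,\qquad \Tb=r\eb,\qquad p=\Theta\phi,\qquad \pb=\Tb\phi,\qquad m=\tfrac12(1-F).
\]
Then $r\nabla_ee=p^2e$, $r\nabla_e\eb=-p^2\eb$, $r\nabla_{\eb}e=-me$ and $r\nabla_{\eb}\eb=m\eb$. The system \eqref{ESF} reads
\begin{equation}\label{bg}
\begin{gathered}
\Theta A=p^2A,\qquad \Theta F=2m-p^2F,\qquad \Tb F=mF-2\pb^2,\\
\Theta\pb=-p^2\pb-\tfrac12Fp,\qquad \Tb p=-\pb-mp.
\end{gathered}
\end{equation}
On functions of $(u,r)$ we have
\begin{equation}\label{comm}
\begin{gathered}
\Theta\Tb-\Tb\Theta=(1-p^2)\Tb+(\tfrac12-F)\Theta,\\
\cW:=r^2\Box_g=2\Tb(\Theta+1)+2m\Theta=2(\Theta+p^2)\Tb+F\Theta .
\end{gathered}
\end{equation}

Define $N=Au/r$ and $M=1+NF/2$. Then $S=M\Theta-N\Tb$, and in particular
\begin{equation}\label{ss}
Mp-N\pb=-k.
\end{equation}
Let $s=\int_0^{r/u}(\rho M)^{-1}d\rho$, where $\rho$ stands for $r/u$, and let $x=ue^s$. Then $\Tb x=0$ and $Sx=x$. A function with $Sf=-\lambda f$ is $x^{-\lambda}$ times a function of $s$, which we call its profile and denote by the same letter. With $'=d/ds$, the frame acts on profiles by
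\begin{equation}\label{profile}
N\Tb f=f',\qquad M\Theta f=f'-\lambda f.
\end{equation}
The axis is $s=0$, and $\cN$ corresponds to $s=\infty$.

\begin{lemma}\label{bglemma}
Let $F_\infty=(1+k^2)^{-1}$. The following hold with constants independent of $k$.
\begin{enumerate}
\item $-k<p<0<\pb\leq ks/2$, $F_\infty\leq F\leq1$ and $M|p|+N\pb=k$.
\item For $s\leq1$, $N=2/s+O(1)$, $M=1/s+O(1)$, $|p|+\pb=O(s)$ and $m=O(s^2)$.
\item For $s\geq 1$, $C^{-1}\leq Ne^{qs}\leq C$ and $|p+k|+|F-F_\infty|\leq Cs^2e^{-qs}$.
\end{enumerate}
As $k\to0$, $(p,\pb,F,N)$ converges locally uniformly to the Minkowski values $(0,0,1,2/(e^s-1))$.
\end{lemma}
\begin{proof}
By \eqref{bg} and \eqref{profile},
\begin{equation}\label{bgode}
\begin{gathered}
p'=-N(\pb+mp),\qquad \pb'=-M(p^2\pb+\tfrac12Fp),\\
F'=M\big(1-(1+p^2)F\big)=N(mF-2\pb^2),\qquad (1/N)'=(1/N+F/2)(1-p^2).
\end{gathered}
\end{equation}
Near the axis $p\sim-kr/u$ and $\pb\sim kr/2u$. While $p<0$ and $F>0$, the product $A\pb$ increases, so $\pb>0$. Then $p+k=N(\pb-Fp/2)>0$ by \eqref{ss}, and the equation for $F$ keeps $F$ in $[F_\infty,1]$. At a first zero of $p$ we would have $p'=-k<0$, which is impossible. Also $\pb'\leq M|p|/2\leq k/2$. This proves (1).

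The last equation in \eqref{bgode} gives $s/4\leq1/N\leq(e^s-1)/2$. Hence $|p|\leq k/M=O(s)$ for $s\leq 1$, and $\Theta(2mr)=rFp^2$ gives $m=O(s^2)$. Thus $(1/N)'=\frac12+O(s)$, which proves (2).

For $s\geq1$, the inequality $(1/N)'\geq q/N$ gives $N\leq Ce^{-qs}$. Then $p+k=O(sN)$ and $(\log N)'=-q+O(sN)$. The bound for $F-F_\infty$ follows from the first form of its equation. The last assertion follows from (1) and the equation for $1/N$.
\end{proof}

\subsection{regularity at the cone}
In this subsection $k$ is fixed. Let $z=e^{-qs}$. A smooth function on $[1,\infty)$ belongs to $\cC_0$ if, after subtracting a constant, it and all its derivatives are $O(e^{-k^2s})$. Inductively,
\[
\cC_{j+1}=\{f\in\cC_0:\ e^{qs}f'\in\cC_j\}.
\]
An element of $\cC_j$ is a $C^{j,\alpha}$ function of $z$ up to $z=0$. Each $\cC_j$ is an algebra which is closed under $d/ds$. It is also closed under taking reciprocals of functions bounded away from zero. We have $z\cC_j\subset\cC_{j+1}\subset\cC_j$, and an element of $\cC_{j+1}$ with limit zero lies in $z\cC_j$.

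\begin{lemma}\label{odelemma}
Suppose $f'=(\nu+\omega)f+f_0$, where $\nu>0$ is a constant, $f_0\in\cC_j$, and $\omega\in\cC_1\cap\cC_j$ tends to zero. If $f=O(e^{\nu_1s})$ for some $\nu_1<\nu$, then $f\in\cC_j$.
\end{lemma}
\begin{proof}
The integrating factor $\exp\int_s^\infty\omega$ lies in $\cC_j$, so we may assume $\omega=0$. Then $f(s)=-\int_0^\infty e^{-\nu y}f_0(s+y)\,dy$.
\end{proof}

\begin{lemma}\label{rough}
The functions $p$, $F$, $M$ and $N/z$ lie in $\cC_1$. The function $\pb$ lies in $\cC_0$ but not in $\cC_1$.
\end{lemma}
\begin{proof}
By Lemma \ref{bglemma} and \eqref{bgode}, every derivative of $N$, $p+k$ and $F-F_\infty$ is $O(s^Cz)$ for some $C$. So $\pb'=-k^2\pb+kF_\infty/2+O(s^Cz)$, and this relation can be differentiated. Since $q>k^2$, we get $\pb\in\cC_0$ with limit $F_\infty/2k$. The identity $(\log(N/z))'=q-M(1-p^2)$ gives $N/z\in\cC_0$. The forms of $p'$ and $F'$ containing the factor $N$ now give $p,F\in\cC_1$, and then $M,N/z\in\cC_1$. That $\pb\notin\cC_1$ is proved in Appendix \ref{appB}.
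\end{proof}

Put $v=-u^q$, so that $z=-v/x^q$. Since $(\log(r/x))'=NF/2\in z\cC_1$, the ratio $r/x$ lies in $\cC_2$ and has a positive limit. Hence, for $j\leq2$, a function whose profile lies in $\cC_j$ is $C^{j,\alpha}$ in $(v,r)$ up to $\cN=\{v=0,\ r>0\}$. In these coordinates
\[
g=-F\mathcal A^2dv^2+2\mathcal A\,dv\,dr+r^2\gamma,\qquad \eb=\tfrac F2\partial_r+\mathcal A^{-1}\partial_v,\qquad \mathcal A=\frac{r}{qx^q}\cdot\frac Nz .
\]
So $g$ and $\phi$ are $C^{1,\alpha}$ up to $\cN$.

\subsection{linearized equations for even solutions}
Indices $A,B,C$ refer to the quotient by the rotations and $a,b$ to the sphere. Let $Y$ be a real spherical harmonic of degree $\ell\geq2$, and let $D$ be the connection of $\gamma$. We put $L=\ell(\ell+1)$ and $Y_{ab}=D_aD_bY+\frac L2Y\gamma_{ab}$.

\begin{definition}
A \emph{mode with rate $\lambda$} is a smooth solution $(h,\dot\phi)$ on $\cI$ of the linearization of \eqref{ESF} such that $\mathcal L_Sh=(2-\lambda)h$ and $S\dot\phi=-\lambda\dot\phi$. It is \emph{pure gauge} if $(h,\dot\phi)=(\mathcal L_\xi g,\xi\phi)$ for some vector field $\xi$ on $\cI$. It is \emph{regular at the cone} if the following hold.
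\begin{enumerate}
\item For large $s$ it is in the Bondi gauge $h(e,e)=h(e,\partial_a)=\gamma^{ab}h_{ab}=0$.
\item The components of $h$ in the coordinates $(v,r,\theta^a)$ are $C^{1,\alpha}$ up to $\cN$.
\item The free data $h_{ab}$ and $\dot\phi$ are $C^{2,\alpha}$ up to $\cN$.
\end{enumerate}
\end{definition}

For $\lambda>0$ a mode grows like $u^{-\lambda}$ relative to the background along the orbits of $S$. Condition (1) keeps $\cN$ null, and condition (3) places the free data one full derivative above the threshold.

In the Regge-Wheeler gauge an even solution has the form
\begin{equation}\label{RWform}
h=H_{AB}Y\,dx^Adx^B+r^2KY\gamma,\qquad \dot\phi=\psi Y,\qquad g^{AB}H_{AB}=0.
\end{equation}
The quantities $H$, $K$ and $\psi$ are gauge-invariant \cite{GS}. In particular \eqref{RWform} is pure gauge only if it vanishes. Define
\begin{gather*}
P=H(e,e),\qquad \Pb=H(\eb,\eb),\qquad Z=\tfrac12FP-\Theta K,\qquad \Zb=\Pb-\Tb K,\\
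\Lambda_0=L+1-3F,\qquad \Lambda=\Lambda_0+4p\pb.
\end{gather*}
The functions $Z,\Zb$ are the components of the Zerilli one-form of \cite{COS}.

\begin{lemma}\label{RWlemma}
Suppose that \eqref{RWform} is smooth on $\cI$ and satisfies
\begin{align}
(\Tb+2m)P&=\Theta K+4p\psi,\label{R1}\\
(\Theta+2p^2)\Pb&=\Tb K+4\pb\psi,\label{R2}\\
\cW K&=(L-2)K+(8\pb+4Fp)\psi+2(1-p^2)\Pb+(\tfrac12F^2-2\pb^2)P,\label{R3}\\
\cW\psi&=(L+8p\pb)\psi+(\Theta p+p-p^3)\Pb+\big(\Tb\pb+(\tfrac F2-m)\pb\big)P.\label{R4}
\end{align}
Then it solves the linearization of \eqref{ESF}. Moreover,
\begin{align}
(\Theta+2-p^2)Z+\tfrac12\Lambda P&=4p(\Theta+1)\psi,\label{R5}\\
(\Tb+F-m)\Zb+\tfrac12\Lambda\Pb&=4\pb(\Tb+\tfrac F2)\psi,\label{R6}\\
\Tb Z&=-\tfrac12Z-\tfrac12(L-2)K-\Zb-4\pb\psi+p^2\Pb,\label{R7}\\
(\Theta+1+p^2)\Zb&=-\tfrac12FZ-\tfrac12(L-2)K-2Fp\psi+\pb^2P.\label{R8}
\end{align}
\end{lemma}
The proof is given in Appendix \ref{appA}. We can now state the result.

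\begin{theorem}[precise version]\label{main}
For every $\delta>0$ there is $\eta>0$ with the following property. Let $0<k^2<1/3$ and $\ell\geq2$ satisfy $\min\{k,1/\ell\}<\eta$. Then there is a real number $\lambda$ with
\[
|\lambda-(1-k^2)|<\delta
\]
such that each spherical harmonic $Y$ of degree $\ell$ carries a mode with rate $\lambda$ which is regular at the cone and is not pure gauge. On $\cN$ this mode satisfies $h_{ab}=c\,r^{2-\lambda}Y_{ab}$ with $c\neq0$.
\end{theorem}

The last statement says that the linearized shear of $\cN$ outgrows the expansion of $\cN$ by the factor $r^{-\lambda}$. Taking $\delta=1/6$ and using different harmonics, we obtain the following consequence.

\begin{corollary}
For every $0<k^2<1/3$, the modes which are regular at the cone span an infinite dimensional space in which each nonzero element has a gauge-invariant quantity growing at least like $u^{-1/2}$ along some orbit of $S$. No finite set of linear conditions on the data removes this growth.
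\end{corollary}

\section{Estimate near the axis}
In this section we construct the two solutions of \eqref{R1}--\eqref{R4} which are smooth on the axis, and we control them as $\ell\to\infty$. Throughout, $\lambda$ is complex with $|\lambda|\leq2$.

\subsection{axis solutions}
Following the choice of variables in \cite{MG}, we subtract the leading part of $H$ by writing
\[
P=\frac NM(K+R),\qquad \Pb=\frac MN(K+\Rb).
\]
Let $\Psi=(K,\psi)$, $\mathbf R=(R,\Rb)$ and $\kappa^2=LMN/2$. By \eqref{bgode},
\[
M'/M=N(\tfrac12-F),\qquad N'/N=-M(1-p^2),\qquad (\log(N/M))'=-1+Mp^2-Nm<0.
\]
Using \eqref{profile}, equations \eqref{R1}--\eqref{R4} become
\begin{equation}\label{axis}
\begin{split}
&\Psi''+(2M-1-\lambda)\Psi'-\lambda(M-1)\Psi-\kappa^2\Psi=(f_1,f_2),\\
&R'=-\lambda K+4Mp\psi+(1-Mp^2-Nm)(K+R),\\
&\Rb'=4N\pb\psi-(1-\lambda+Mp^2+Nm)(K+\Rb),
\end{split}
\end{equation}
where
\begin{align*}
f_1&=MN\big((4\pb+2Fp)\psi-K\big)+(1-p^2)M^2(K+\Rb)+(\tfrac14F^2-\pb^2)N^2(K+R),\\
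f_2&=4MNp\pb\,\psi+\tfrac12(\Theta p+p-p^3)M^2(K+\Rb)+\tfrac12\big(N\pb'+(\tfrac F2-m)N^2\pb\big)(K+R).
\end{align*}
By Lemma \ref{bglemma}, the coefficients in $f_1,f_2$ are $O(M^2)$ and those in the equations for $\mathbf R$ are $O(1)$, uniformly in $k$ and $\ell$. As $s\to0$ we have $f_1=(R+\Rb)/s^2$ and $f_2=0$, up to terms with coefficients $O(1/s)$.

For fixed $\ell$, the system for $(\Psi,s\Psi',\mathbf R)$ therefore has a regular singular point at $s=0$, with exponents $\ell$, $0$ and $-\ell-1$, each of multiplicity two. Since $\ell$ is the largest exponent, a Volterra iteration from $s=0$ gives, for each $\Psi_0\in\mathbb C^2$, a unique solution with
\begin{equation}\label{axisexp}
(\Psi,s\Psi',\mathbf R)=s^\ell\big((\Psi_0,\ell\Psi_0,0)+O(s)\big).
\end{equation}
We call these the \emph{axis solutions}. They are holomorphic in $\lambda$, and real when $\lambda$ and $\Psi_0$ are real. The bounds on the coefficients are uniform in $k$, so as $k\to0$ they converge locally uniformly to the axis solutions of Minkowski space.

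\begin{lemma}\label{smooth}
An axis solution defines a smooth pair \eqref{RWform} on $\cI$. Hence it is a mode with rate $\lambda$.
\end{lemma}
\begin{proof}
Put $T=(x+u)/2$ and $\varrho=(x-u)/2$. Then $g=\Omega^2(-dT^2+d\varrho^2)+r^2\gamma$, where $\Omega^2$, $r/\varrho$ and $\phi$ are smooth and even in $\varrho$. The coefficients of the regular singular system are smooth, so $s^{-\ell}(\Psi,\mathbf R)$ is smooth up to $s=0$. The covariant form of \eqref{R1}--\eqref{R4} is invariant under $(\varrho,r)\mapsto(-\varrho,-r)$. The Taylor series of a solution of order $s^\ell$ is determined by $\Psi_0$, so this reflection multiplies it by $(-1)^\ell$.

Write $H=H_0(dT^2+d\varrho^2)+2H_1dT\,d\varrho$. By \eqref{axisexp}, $H_0-\Omega^2K$ and $H_1$ are $O(\varrho^{\ell+1})$. By parity, the functions
\[
K/\varrho^\ell,\qquad \psi/\varrho^\ell,\qquad H_1/\varrho^{\ell+1},\qquad (H_0-\Omega^2K)/\varrho^{\ell+2}
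\]
are smooth and even. Since $\varrho^\ell Y$, $\varrho\,d\varrho$ and $\Omega^2d\varrho^2+r^2\gamma$ are smooth in Cartesian coordinates, so are $h$ and $\dot\phi$. Now apply Lemma \ref{RWlemma}.
\end{proof}

\subsection{large angular number}
Let $w_\pm=\Psi\pm\Psi'/\kappa$. We have $\kappa'/\kappa=O(M)$. Wherever $\kappa\geq M$, \eqref{axis} gives
\begin{equation}\label{wpm}
|w_\pm'\mp\kappa w_\pm|+|\mathbf R'|\leq CM\big(|w_+|+|w_-|+|\mathbf R|\big),
\end{equation}
with $C$ independent of $k,\ell$ and $\lambda$. Fix a constant $\Gamma\geq 1$ which is large compared with $C$. The ratio $N/M$ decreases from $2$ to $0$. For $L>\Gamma^2$ there is thus a unique $s_L$ at which $LN/M=2\Gamma^2$, and $\kappa\geq\Gamma M$ on $(0,s_L]$. By Lemma \ref{bglemma}, $s_L\to\infty$ and $s_L=O(\log L)$ as $L\to\infty$, uniformly in $k$.

\begin{lemma}\label{cone}
On $(0,s_L]$ every nonzero axis solution satisfies
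\[
|w_-|^2+|\mathbf R|^2<|w_+|^2,\qquad |w_+|'\geq\tfrac12\kappa|w_+|.
\]
\end{lemma}
\begin{proof}
The first inequality holds for small $s$ by \eqref{axisexp}, since $s\kappa\to\sqrt L$. Up to a first point of equality, \eqref{wpm} gives
\[
(|w_+|^2)'\geq(2\kappa-C'M)|w_+|^2,\qquad (|w_-|^2+|\mathbf R|^2)'\leq C'M|w_+|^2,
\]
where $C'$ depends only on $C$. For $\Gamma$ large this yields the second inequality and shows that equality is never reached.
\end{proof}

\subsection{two limits}\label{limits}
We will argue along sequences $(k_n,\ell_n)$ of two types:
\begin{itemize}
\item[(I)] $\ell_n\to\infty$ and $k_n\to k_*\in[0,3^{-1/2}]$;
\item[(II)] $\ell_n=\ell$ is fixed and $k_n\to k_*=0$.
\end{itemize}
We usually omit the index $n$, which is assumed to be large. Set
\[
\lambda_*=1-k_*^2,\qquad \ep=1/100,\qquad \Delta=\{\lambda\in\mathbb C:|\lambda-\lambda_*|<\ep\}.
\]
Let $s_0=s_L$ in case (I) and $s_0=1$ in case (II), and put $t=s-s_0$ and $\tau=LN$. For $t\geq0$, Lemma \ref{bglemma} gives, uniformly in $n$,
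\begin{equation}\label{unif}
\tau\leq Ce^{-qt},\qquad (M-1)+|p+k|+|F-F_\infty|\leq C(1+t)^2e^{-qt},\qquad \pb^{\,j}/L\leq C_j(1+t)^j.
\end{equation}
In case (I) we also have, locally uniformly in $t\in\mathbb R$,
\begin{equation}\label{limI}
M\to1,\quad p\to-k_*,\quad F\to(1+k_*^2)^{-1},\quad \tau\to2\Gamma^2e^{-\lambda_*t},\quad \pb^{\,j}/L\to0 .
\end{equation}
Hence the coefficients of \eqref{axis} converge, with $\kappa^2\to\tau/2$.

We fix a basis $C_1,C_2$ of axis solutions as follows. In case (II) we let $\Psi_0$ run through the standard basis of $\mathbb C^2$. In case (I), Lemma \ref{cone} shows that $\Psi_0\mapsto w_+(s_0)$ is invertible, and we let $w_+(s_0)$ run through the standard basis. In that case the values at $t=0$ are bounded, so Montel's theorem applies. Together with the growth estimate of Lemma \ref{cone}, this proves the following.

\begin{lemma}\label{axislimit}
Along a subsequence, $C_1$ and $C_2$ converge with their derivatives, locally uniformly in $t$ and in $\lambda\in\Delta$. The limits are holomorphic in $\lambda$ and real for real $\lambda$, and no nontrivial combination of them has $K\equiv\psi\equiv0$. In case (I), $\Psi$, $\Psi'$ and $\mathbf R$ decay faster than any exponential as $t\to-\infty$.
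\end{lemma}

\section{Estimate near the cone}
The last coefficient in \eqref{R4} contains $\Tb\pb$, which is unbounded at $\cN$. In this section we remove it by a gauge transformation and describe the solutions which are regular at $\cN$.

\subsection{gauge variable}
Take an axis solution, possibly zero, and a function $X$ with $SX=-\lambda X$ which solves
\begin{equation}\label{Xeq}
(\Theta+1-p^2)X=\tfrac12P .
\end{equation}
Define
\[
\Xb=\tfrac12(K-FX),\qquad \Phi=\psi-\pb X-p\Xb,\qquad V=\Pb-2\Tb\Xb,\qquad W=V-(2F-1)\Xb .
\]
Let $\xi$ be the vector field orthogonal to the spheres with $g(\xi,e)=rXY$ and $g(\xi,\eb)=r\Xb Y$. After subtracting $(\mathcal L_\xi g,\xi\phi)$ from \eqref{RWform} we have $h(e,e)=0$, $h_{ab}=0$, $h(\eb,\eb)=WY$ and $\dot\phi=\Phi Y$. Besides $X$, $\Xb$ and $\Phi$, we use the four unknowns
\[
B=\Tb X,\qquad \Pi=\Tb\Phi-\tfrac12pW,\qquad Z_1=Z-2p^2\Xb,\qquad Z_2=\Zb-2\pb^2X+\Lambda_0\Xb.
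\]

\begin{lemma}\label{system}
These seven functions satisfy
\begin{equation}\label{seven}
\begin{split}
\Tb X&=B,\\
\Tb\Phi&=\Pi+\tfrac12pW,\\
\Tb Z_1&=-\tfrac12Z-\tfrac12(L-2)K-\Zb-4\pb\psi+p^2V+4p(\pb+mp)\Xb,\\
\Tb Z_2&=-(F-m)\Zb-\tfrac12\Lambda V+4\pb\,\Tb\Phi+2\pb^2B+2F\pb\psi+(2\pb^2-4mp\pb-3mF)\Xb,\\
\Theta\Xb&=(F-\tfrac12)X-\tfrac12Z,\\
\Theta B&=(\tfrac14F-m)P-\tfrac12Z+2p(\Phi+p\Xb)-2mp^2X+(\tfrac12-F)\Theta X,\\
\Theta\Pi&=-p^2\Pi+\tfrac12(L\psi+pW-F\Theta\Phi).
\end{split}
\end{equation}
The right sides are expressed through the seven unknowns by the definitions above, by \eqref{Xeq} and by
\begin{equation}\label{aux}
V=Z_2-\Lambda_0\Xb+F(B+mX),\qquad M\Theta X=NB-\lambda X,\qquad M\Theta\Phi=N\Tb\Phi-\lambda\Phi.
\end{equation}
\end{lemma}
The computation is carried out in Appendix \ref{appA}. Note that $\Tb\pb$ does not occur in \eqref{seven}, and that $\pb$ does not occur in the equations for $\Xb$ and $B$.

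\subsection{tame solutions}
We now regard \eqref{seven} as a system of ordinary differential equations for
\[
U=(\mathbf a,\mathbf b),\qquad \mathbf a=(LX,\ \Phi,\ Z_1,\ Z_2/L),\qquad \mathbf b=(\Xb,\ B,\ \Pi/L).
\]
By \eqref{profile} it has the form
\begin{equation}\label{ab}
\mathbf a'=\tau\,\mathbf E_1U,\qquad \mathbf b'=\mathbf T\,\mathbf b+\mathbf E_2\,\mathbf a .
\end{equation}
The following facts are read off from \eqref{seven}.
\begin{itemize}
\item The entries of $\mathbf E_1$, $\mathbf E_2$ and $\mathbf T$ are polynomials in $\lambda$, $F$, $p$, $\pb$, $\tau$, $M^{\pm1}$ and $1/L$. Every monomial containing $\pb$ also contains $1/L$.
\item The matrix $\mathbf T$ is lower triangular, with diagonal entries
\[
\lambda-Mp^2,\qquad \lambda-mN,\qquad \lambda-Mp^2-\tfrac12FN .
\]
\end{itemize}
In both cases of subsection \ref{limits}, the coefficients therefore converge to those of a limit system. Put
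\[
\tilde U=\operatorname{diag}(1,1,1,1,e^{-\ep t},e^{-2\ep t},e^{-3\ep t})\,U,
\]
and call a function $U$ \emph{tame} if $\tilde U$ is bounded for $t\geq0$. By \eqref{unif},
\[
\tilde U'=(\mathbf D+\mathbf E)\tilde U,\qquad \mathbf D=\operatorname{diag}(0,0,0,0,\lambda-k^2-\ep,\lambda-2\ep,\lambda-k^2-3\ep),
\]
where $|\mathbf E|\leq Ce^{-\ep t/2}$ for $t\geq0$, uniformly in $n$ and in $\lambda\in\Delta$. The last three entries of $\mathbf D$ have positive real part, since $\lambda_*-k_*^2\geq1/3$. As in Levinson's theorem \cite[Chapter 3]{CL}, the tame solutions are then exactly the bounded solutions of
\[
\tilde U(t)=(\mathbf a_\infty,0)-\int_t^\infty e^{(t-y)\mathbf D}\,\mathbf E(y)\tilde U(y)\,dy,\qquad \mathbf a_\infty=\lim_{t\to\infty}\mathbf a\in\mathbb C^4.
\]
This is a Volterra equation with an integrable kernel, so its Neumann series converges. Dominated convergence gives the next lemma.

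\begin{lemma}\label{tame}
The tame solutions form a space of dimension four. Let $T_1,\dots,T_4$ be the basis for which $\mathbf a_\infty$ runs through the standard basis. The $T_j$ are holomorphic in $\lambda\in\Delta$ and real for real $\lambda$. The $\tilde T_j$ are bounded uniformly in $t\geq0$, $\lambda$ and $n$. As $n\to\infty$, the $T_j$ converge to the corresponding basis of the limit system.
\end{lemma}

We do not claim that every tame solution of \eqref{seven} solves the linearized Einstein equations. We will use only those which come from axis solutions.

\subsection{Bondi gauge}
In this subsection $n$ is fixed and $\lambda\in\Delta$ is real.

\begin{proposition}\label{regular}
Suppose that an axis solution and a solution $X$ of \eqref{Xeq} give a tame $U$. Then $X\in\cC_2$ and $\Phi\in\cC_1$. After a gauge transformation which is smooth on $\cI$, the axis solution becomes a mode which is regular at the cone. On $\cN$ it satisfies $h_{ab}=-2\lambda^{-1}X(\infty)\,r^2x^{-\lambda}Y_{ab}$.
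\end{proposition}
\begin{proof}
By Lemma \ref{rough} the coefficients of \eqref{ab} lie in $\cC_0$. So all derivatives of $U$ are $O(e^{3\ep s})$, and those of $\mathbf a$ are $O(e^{(3\ep-q)s})$. As $q-3\ep>k^2$, we get $\mathbf a\in\cC_0$. Lemma \ref{odelemma}, applied in turn to $\Xb$, $B$ and $\Pi$, gives $\mathbf b\in\cC_0$. The first equation in \eqref{ab} then gives $\mathbf a\in\cC_1$. The equations for $\Xb$ and $B$ have coefficients in $\cC_1$, so Lemma \ref{odelemma} gives $\Xb,B\in\cC_1$. Hence $W\in\cC_1$ by \eqref{aux}, and $X\in\cC_2$ because $X'=NB$.

Next define
\[
J(s)=-\int_0^\infty e^{-\lambda y}(MX)(s+y)\,dy,\qquad \Xb_J=\Xb-\tfrac12LJ .
\]
Then $\Theta J=X$ and $J(\infty)=-X(\infty)/\lambda$. Since $M\in1+z\cC_1\subset\cC_2$, we have $J\in\cC_2$. Let $\xi$ be the vector field with
\[
g(\xi,e)=rXY,\qquad g(\xi,\eb)=r\Xb_JY,\qquad g(\xi,\partial_a)=-r^2JD_aY.
\]
Multiply $\xi$ by a smooth function of $s$ which vanishes for $s\leq1$ and equals $1$ for $s\geq2$, and subtract the resulting pure gauge solution from \eqref{RWform}. We obtain a mode with rate $\lambda$. For $s\geq2$ it satisfies $h(e,e)=h(e,\partial_a)=0$ and
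\begin{gather*}
h_{ab}=2r^2JY_{ab},\qquad h(\eb,\partial_a)=r(\Tb J-\Xb_J)D_aY,\qquad h(\eb,\eb)=W_JY,\\
h(e,\eb)=-\big((\Theta+1+p^2)\Xb_J+B+\tfrac12X\big)Y,\qquad \dot\phi=\Phi_JY,
\end{gather*}
where
\[
W_J=W+L(\Tb+\tfrac F2-m)J,\qquad \Phi_J=\Phi+\tfrac12LpJ.
\]
All these profiles lie in $\cC_1$, and $J\in\cC_2$.

It remains to show that $\Phi_J\in\cC_2$. In this gauge the linearized wave equation \eqref{wave} reads
\[
2(\Theta+p^2)\Tb\Phi_J=L\Phi_J-F\Theta\Phi_J+(\Theta+1+p^2)(pW_J)-Lp(\Tb J-\Xb_J).
\]
The right side lies in $\cC_1$, and $\Tb\Phi_J$ is bounded. Lemma \ref{odelemma} gives $\Tb\Phi_J\in\cC_1$, that is, $\Phi_J\in\cC_2$.
\end{proof}

\section{Construction of the modes}

\subsection{Evans function}
To each of $C_1,C_2$ we attach the solution of \eqref{Xeq} with $X(s_0)=0$, and we denote the resulting solutions of \eqref{ab} again by $C_1,C_2$. A third solution $G$ comes from the zero axis solution and the homogeneous solution of \eqref{Xeq}. Its profiles are
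\begin{equation}\label{G}
\begin{gathered}
LX=\frac{N}{N(s_0)}\,e^{\lambda t},\qquad B=\frac{\lambda-M(1-p^2)}{\tau(s_0)}\,e^{\lambda t},\\
\Xb=-\tfrac12FX,\qquad \Phi=-(\pb-\tfrac12Fp)X,\qquad Z=\Zb=0 .
\end{gathered}
\end{equation}
This solution is the displacement described in the introduction.

The solutions $C_1,C_2,G$ converge to solutions of the limit system. In case (II) this is immediate. In case (I) it follows from Lemma \ref{axislimit}, from \eqref{limI} and from the identities
\begin{gather*}
(LX)'=\tfrac12\tau(K+R)+\big(\lambda-M(1-p^2)\big)LX,\qquad B=(LX)'/\tau,\\
\Zb/L=\big(M(K+\Rb)-K'\big)/\tau,\qquad \Tb\Phi/L=\Phi'/\tau .
\end{gather*}
Write $\zeta$ for the limit of $\Zb/L$. In the limit (I) the definitions reduce to
\begin{equation}\label{limdef}
K=2\Xb,\qquad \Phi=\psi+\tfrac12k_*K,\qquad \zeta=Z_2/L-\Xb,\qquad \Pi/L=\Phi'/\tau+\tfrac12k_*\zeta,
\end{equation}
and the only nonzero components of $G$ are
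\begin{equation}\label{Glim}
LX=e^{(\lambda-\lambda_*)t},\qquad B=\frac{\lambda-\lambda_*}{2\Gamma^2}\,e^{\lambda t}.
\end{equation}

Let $\mathbf M_n(\lambda)$ be the $7\times7$ matrix whose columns are the values of $T_1,\dots,T_4,C_1,C_2,G$ at $t=0$, and put
\[
\mathcal E_n(\lambda)=\det\mathbf M_n(\lambda).
\]
This function is holomorphic on $\Delta$ and real on the real axis. Along the subsequence of Lemma \ref{axislimit}, it converges locally uniformly to $\mathcal E_*=\det\mathbf M_*$, where $\mathbf M_*$ is formed from the limit solutions.

\subsection{limit problem}
In this subsection all solutions belong to the limit system.

\begin{lemma}\label{Gtame}
At $\lambda=\lambda_*$ the solution $G$ is tame and its component $LX$ has a nonzero limit. The derivative $\partial_\lambda G$ is not tame.
\end{lemma}
\begin{proof}
In case (I) this is clear from \eqref{Glim}. In case (II) we have $\lambda_*=1$, $p=\pb=0$ and $N=2/(e^s-1)$. By \eqref{G}, at $\lambda=1$ the functions $X$ and $B=-Ne^t/2\tau(s_0)$ are bounded, $X(\infty)\neq0$ and $\Phi=\Pi=0$. On the other hand, $\partial_\lambda B=e^t/\tau(s_0)+O(1+t)$.
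\end{proof}

\begin{lemma}\label{rigid}
Let $\lambda=\lambda_*$ and $C=c_1C_1+c_2C_2$. If $C+c_3G+c_4\partial_\lambda G$ is tame, then $c_1=c_2=0$.
\end{lemma}
\begin{proof}
We may assume that the coefficients are real. We use an elementary fact. Let $f$ be a nonzero real solution of $f''+\beta f'=Qf$ on $(t_-,\infty)$, where $Q>0$, and suppose $f\to0$ as $t\to t_-$. Then $ff'>0$ at some point. From that point on, $|f|$ and $|f'|\exp\int\beta$ increase. Thus, for large $t$, $f'$ has a fixed sign and
\begin{equation}\label{grow}
|f'|\geq c\exp\Big(-\int_0^t\beta\Big),\qquad c>0.
\end{equation}

\emph{Case (I).} By \eqref{limdef} and \eqref{Glim}, $\zeta$ and $\Pi/L$ vanish on $G(\lambda)$ for all $\lambda$. So on $C$ they are $O(e^{3\ep t})$. Write $\mathcal D=\tau^{-1}d/dt$ and $\Pb_1=(K+\Rb)/\tau$, and note that $\Theta=d/dt-\lambda$ in the limit. Divide the definition of $\Zb$ by $L$, equation \eqref{R6} by $L^2$ and equation \eqref{R8} by $L$. Passing to the limit gives
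\[
\zeta=\Pb_1-\mathcal DK,\qquad \Pb_1=-2\mathcal D\zeta,\qquad K=-2(\Theta+1+k_*^2)\zeta .
\]
Hence $\zeta=2\mathcal D(\Theta+k_*^2)\zeta$, which at $\lambda=\lambda_*$ is
\[
\zeta''-(1-2k_*^2)\zeta'=\tfrac12\tau\zeta .
\]
By Lemma \ref{axislimit}, $\zeta\to0$ as $t\to-\infty$. If $\zeta\not\equiv0$, then \eqref{grow} gives $|\zeta|\geq ce^{t/3}$ for large $t$, a contradiction. So $\zeta\equiv0$, and then $K\equiv\Rb\equiv0$.

The limit of \eqref{axis} now gives $\psi''+k_*^2\psi'=\frac12\tau\psi$, and \eqref{limdef} gives $\Pi/L=\psi'/\tau$. If $\psi\not\equiv0$, then \eqref{grow} yields $|\Pi/L|\geq ce^{(1-2k_*^2)t}$, again a contradiction. Thus $K\equiv\psi\equiv0$, and Lemma \ref{axislimit} gives $c_1=c_2=0$.

\emph{Case (II).} Put $\mathcal H=-(L-2)K-Z-2\Zb$. On Minkowski space, \eqref{R7} and \eqref{R8} say $2\Tb Z=2\Theta\Zb=\mathcal H$. Together with \eqref{R5} and \eqref{R6} they give
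\[
(\Theta+1)\mathcal H=LZ,\qquad (\Tb+\tfrac12)\mathcal H=L\Zb,\qquad \cW\mathcal H=L\mathcal H .
\]
Also $\cW\psi=L\psi$ and $\Tb\psi=\Pi$. The quantities $\mathcal H$, $\Zb$ and $\Pi$ are constant linear combinations of the components of $U$, and they vanish on $G(\lambda)$ for all $\lambda$. So on $C$ both $\Tb\mathcal H$ and $\Tb\psi$ are $O(e^{3\ep t})$.

At $\lambda=1$ the equation $\cW f=Lf$ reads
\[
f''+2(M-1)f'=(\kappa^2+M-1)f,
\]
and $M-1$ is positive and integrable at infinity. By \eqref{grow}, a nonzero solution which vanishes at $s=0$ has $|\Tb f|=|f'|/N\geq ce^t$ for large $t$. Therefore $\mathcal H\equiv\psi\equiv0$. It follows that $Z\equiv\Zb\equiv0$, and then $K\equiv0$ because $L>2$.
\end{proof}

\begin{proposition}\label{simple}
The function $\mathcal E_*$ has a simple zero at $\lambda_*$. The kernel of $\mathbf M_*(\lambda_*)$ is spanned by the relation which expresses $G$ as a combination of $T_1,\dots,T_4$.
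\end{proposition}
\begin{proof}
The statement about the kernel follows from Lemmas \ref{Gtame} and \ref{rigid}. Since the kernel is one dimensional, a zero of higher order would give an affine function $\mathbf c(\lambda)$ with $\mathbf c(\lambda_*)\neq0$ and $\mathbf M_*(\lambda)\mathbf c(\lambda)=O((\lambda-\lambda_*)^2)$. The corresponding combination of the seven solutions is then $O((\lambda-\lambda_*)^2)$ at every $t$. At $\lambda_*$, the coefficients of $C_1,C_2$ vanish and the coefficient $c_4$ of $G$ does not.

Differentiate this combination at $\lambda_*$. By Lemma \ref{tame} and the Cauchy estimates, each $\partial_\lambda T_j$ is tame. So $C+c_3G+c_4\partial_\lambda G$ is tame for some $c_3$ and some combination $C$ of $C_1,C_2$. Lemma \ref{rigid} gives $C=0$, and this contradicts Lemma \ref{Gtame}.
\end{proof}

\subsection{proof of the main theorem}
Suppose that Theorem \ref{main} fails for some $\delta>0$. Then there is a sequence of counterexamples $(k_n,\ell_n)$ with $\min\{k_n,1/\ell_n\}\to0$. After passing to a subsequence, it is of type (I) or (II) and Lemma \ref{axislimit} applies.

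By Proposition \ref{simple} and Hurwitz's theorem, for large $n$ the function $\mathcal E_n$ has exactly one zero $\lambda_n$ in a small fixed disc about $\lambda_*$, and $\lambda_n\to\lambda_*$. The zeros are symmetric under conjugation, so $\lambda_n$ is real. Moreover $|\lambda_n-(1-k_n^2)|<\delta$ for large $n$.

A real unit vector in the kernel of $\mathbf M_n(\lambda_n)$ gives a tame solution
\[
U=c_1C_1+c_2C_2+c_3G .
\]
Any limit of these unit vectors spans the kernel of $\mathbf M_*(\lambda_*)$. By Proposition \ref{simple} and Lemma \ref{Gtame}, the coefficient of $T_1$ in such a limit is nonzero. Hence $X(\infty)\neq0$ for large $n$.

We claim that $(c_1,c_2)\neq0$. Otherwise $U$ is a nonzero multiple of $G$. Then \eqref{G} shows that $X$ has no zeros and that
\[
\pb=\tfrac12Fp-\Phi/X .
\]
By Proposition \ref{regular} and $X(\infty)\neq0$, the right side lies in $\cC_1$. This contradicts Lemma \ref{rough}.

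So $c_1C_1+c_2C_2$ is a nonzero axis solution. By Lemma \ref{smooth} it is a mode with rate $\lambda_n$, for any $Y$ of degree $\ell_n$. It is not pure gauge, because it is a nonzero solution of the form \eqref{RWform}. By Proposition \ref{regular} it is gauge equivalent to a mode which is regular at the cone. Since $x/r$ is constant on $\cN$ and $X(\infty)\neq0$, that mode has $h_{ab}=c\,r^{2-\lambda_n}Y_{ab}$ on $\cN$ with $c\neq0$. Thus $(k_n,\ell_n)$ is not a counterexample for large $n$, and the theorem is proved. \qed

\appendix
\section{derivation of equations}\label{appA}

In this appendix $\nabla$ and $\Box$ refer to the quotient metric, and subscripts $A,B,C$ on scalars denote derivatives. The background satisfies $r\Box r=2m$, and the traceless part of $\nabla_A\nabla_Br$ equals that of $-r\phi_A\phi_B$. The Gauss curvature $\mathsf k$ of the quotient is given by $r^2\mathsf k=2m+2p\pb$.

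\begin{proof}[Proof of Lemma \ref{RWlemma}]
For a perturbation of the form \eqref{RWform} one has the standard formulas (see \cite{GS,MG})
\begin{align*}
\delta R_{Aa}&=\tfrac12\big(\nabla^BH_{AB}-K_A\big)D_aY,\\
\delta R_{ab}&=\Big(\tfrac12(L-2)K-2rr^AK_A-\tfrac12r^2\Box K+\nabla^A(rH_{AB}r^B)\Big)Y\gamma_{ab},\\
r^2\delta(\Box_g\phi)&=\Big(\nabla^A(r^2\psi_A)-L\psi+r^2K^A\phi_A-\nabla^A(r^2H_{AB}\phi^B)\Big)Y,
\end{align*}
and, up to a multiple of $g_{AB}$,
\begin{multline*}
\delta R_{AB}=\Big(\big(\mathsf k+\frac{L}{2r^2}\big)H_{AB}+\frac{r^C}{r}\big(\nabla_AH_{BC}+\nabla_BH_{AC}-\nabla_CH_{AB}\big)\\
-\nabla_A\nabla_BK-\frac{r_AK_B+r_BK_A}{r}\Big)Y.
\end{multline*}
Let $\mathsf E=\delta(Ric-2d\phi\otimes d\phi)$. The equation $\mathsf E_{Aa}=0$ is
\[
\nabla^BH_{AB}=K_A+4\psi\phi_A,
\]
whose components are \eqref{R1} and \eqref{R2}. Given this, the equations $\mathsf E_{ab}=0$ and $\delta(\Box_g\phi)=0$ become
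\begin{align*}
\nabla^A(r^2K_A)&=(L-2)K+8rr^A\phi_A\psi+2H^{AB}(r_Ar_B-r^2\phi_A\phi_B),\\
\nabla^A(r^2\psi_A)&=(L+4r^2\phi^A\phi_A)\psi+H^{AB}\nabla_A(r^2\phi_B).
\end{align*}
These are \eqref{R3} and \eqref{R4}.

Under the hypotheses of the lemma, only $\mathsf E_{AB}$ can therefore be nonzero. By the Bianchi identity and $\delta(\Box_g\phi)=0$, the tensor $\mathsf E-\frac12(\operatorname{tr}\mathsf E)g$ is divergence free. The angular component of this identity gives $\operatorname{tr}\mathsf E=0$. The other components give $\nabla^B(r^2\mathsf E_{AB})=0$. In the null coordinates $(u,x)$, this says that $r^2\mathsf E_{uu}$ does not depend on $x$ and that $r^2\mathsf E_{xx}$ does not depend on $u$. Both vanish on the axis, and every radial null line in $\cI$ reaches the axis. Hence $\mathsf E=0$.

The equations $\mathsf E(e,e)=0$ and $\mathsf E(\eb,\eb)=0$ read
\begin{align*}
(2m+2p\pb+\tfrac L2)P+\tfrac F2(\Theta-2p^2)P-(\Tb+2m)P-(\Theta+1-p^2)\Theta K&=4p\Theta\psi,\\
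(2m+2p\pb+\tfrac L2)\Pb+(\Tb-2m)\Pb-\tfrac F2(\Theta+2p^2)\Pb-(\Tb+\tfrac F2-m)\Tb K&=4\pb\Tb\psi.
\end{align*}
Inserting \eqref{R1} and \eqref{R2} gives \eqref{R5} and \eqref{R6}. Finally, by \eqref{bg}, \eqref{R1} and \eqref{R2},
\begin{align*}
\Tb Z&=-(\tfrac12mF+\pb^2)P+\tfrac F2\Theta K+2Fp\psi-\Tb\Theta K,\\
\Theta\Zb&=-2p^2\Pb+\Tb K+4\pb\psi-\Theta\Tb K .
\end{align*}
Eliminating the second derivatives by \eqref{R3} and the two forms of $\cW$ in \eqref{comm} gives \eqref{R7} and \eqref{R8}.
\end{proof}

We also need the linearized wave equation in other gauges. Consider an even perturbation with $h(e,e)=0$, $\gamma^{ab}h_{ab}=0$ and
\[
h(\eb,\eb)=\hat WY,\qquad h(e,\partial_a)=r\chi D_aY,\qquad h(\eb,\partial_a)=r\bar\chi D_aY,\qquad \dot\phi=\hat\Phi Y.
\]
The variation of $\sqrt{-g}\,g^{\mu\nu}$ is $-\sqrt{-g}\,(h^{\mu\nu}-\frac12g^{\mu\nu}\operatorname{tr}h)$. The quotient block of the tensor in parentheses is $\hat WY\,e\otimes e$, and $\nabla_Ae^A=p^2/r$. Therefore $\delta(\Box_g\phi)=0$ reads
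\begin{equation}\label{wave}
\cW\hat\Phi=L\hat\Phi+(\Theta+1+p^2)(p\hat W)-L(\pb\chi+p\bar\chi).
\end{equation}

\begin{proof}[Proof of Lemma \ref{system}]
The first two equations are definitions. The equation for $\Xb$ follows by inserting $K=FX+2\Xb$ and \eqref{Xeq} into the definition of $Z$. Next,
\[
\Tb K=FB+(mF-2\pb^2)X+2\Tb\Xb .
\]
This gives the formula for $V$ in \eqref{aux}; the other two formulas there are instances of \eqref{profile}. Substituting $\Pb=V+2\Tb\Xb$ into \eqref{R7} gives the equation for $Z_1$.

In \eqref{R6} we make the same substitution and use
\[
\Tb\psi=\Tb\Phi+X\Tb\pb+\pb B+p\Tb\Xb-(\pb+mp)\Xb .
\]
The term $4\pb X\Tb\pb$ cancels against the one in $\Tb(2\pb^2X)$. The terms containing $\Tb\Xb$ combine to $(\Lambda-4p\pb)\Tb\Xb=\Lambda_0\Tb\Xb$. Together with $\Tb\Lambda_0=6\pb^2-3mF$, this gives the equation for $Z_2$.

Applying the commutator \eqref{comm} to $X$ and using \eqref{Xeq}, we find
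\[
\Theta B=\tfrac12\Tb P-2p(\pb+mp)X+(\tfrac12-F)\Theta X .
\]
The equation for $B$ now follows from \eqref{R1} and $\Theta K=\frac12FP-Z$.

Finally, apply \eqref{wave} in the gauge of subsection 4.1, where $\chi=-X$ and $\bar\chi=-\Xb$. It gives
\[
2(\Theta+p^2)\Tb\Phi+F\Theta\Phi=L\psi+(\Theta+1+p^2)(pW),
\]
which is the equation for $\Pi$.
\end{proof}

\section{Computation on the background}\label{appB}
We prove the last assertion of Lemma \ref{rough}, that $\pb\notin\cC_1$. Put $\theta=2\pb/F>0$ and $\nu=2m/F$. From \eqref{ss} and $M=1+NF/2$ we obtain
\[
M=\frac{\theta+k}{\theta-p},\qquad \frac{NF}2=\frac{p+k}{\theta-p}.
\]
Equating the two expressions for $F'$ in \eqref{bgode} gives $\nu=-(k\theta+kp+\theta p)$. Moreover,
\[
\theta'=-M(p+\nu\theta),\qquad p'=-\tfrac12NF(\theta+\nu p).
\]
In the variables $a=-k/p-1>0$ and $b=k/\theta-k^2$, with $\beta=1+k^2+b>0$, these equations become
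\[
b'=-\frac{M}{1+a}\,(b^2+k^2b+k^2a),\qquad a'=-\frac{Ma}{(1+a)\beta}\Big((1+a)^2+k^2(a-b-k^2)\Big).
\]
Therefore, while $b>0$,
\[
\Big(\log\frac ba\Big)'=\frac{M}{(1+a)\beta}\Big(\beta\Big(1-2k^2-k^2\frac ab\Big)+(a-b)(a+b+2+k^2)\Big).
\]
The right side is positive when $k^2/(1-2k^2)<b/a\leq1$. This interval is nonempty exactly because $k^2<1/3$. On the axis $b/a\to1$, so $b\geq a$ for all $s$.

As $s\to\infty$ we have $\theta\to1/k$, $a\to0$, $b\to0$ and $M\to1$. Hence $b'\geq-(2k^2+o(1))b$. Since $2k^2<q$, the function $b$ is not $O(e^{-qs})$. But $F\in\cC_1$, so $\pb\in\cC_1$ would imply $b=O(e^{-qs})$. Thus $\pb\notin\cC_1$.

\end{document}
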